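\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\BA}{{\mathbb A}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\Fb}{{\mathfrak b}}
\newcommand{\Fe}{{\mathfrak e}}
\newcommand{\Ff}{{\mathfrak f}}
\newcommand{\Fm}{{\mathfrak m}}
\newcommand{\Fn}{{\mathfrak n}}
\newcommand{\Fp}{{\mathfrak p}}
\newcommand{\RN}{{\mathrm N}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\sym}{{\mathrm{sym}}}
\newcommand{\Res}{\operatorname*{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\half}{\tfrac12}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prob}[thm]{Problem}
\newtheorem{cor}[thm]{Corollary}
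\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Quadratic Twists and Central Values for $\GL_3$]
{Quadratic Twists and Central $L$-values of Cuspidal Automorphic Representations of $\GL_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11F67, 11F70; Secondary 11M32}
\keywords{Quadratic Twists, Central $L$-values, Non-vanishing, Double Dirichlet Series}

\begin{abstract}
Is a cuspidal automorphic representation of $\GL_3$ over a number field determined by the central values of its quadratic twists, and are infinitely many of these values nonzero? For general representations the known answers are conditional. We settle both questions for all unitary cuspidal representations of $\GL_3$ over all number fields, with the twisting character prescribed at finitely many places. We show that the central values, as functions of the quadratic character, satisfy no linear relations except those given by the functional equation, and that $\gg X^{1/2-\epsilon}$ of the twists of conductor at most $X$ are nonzero. Both results follow from an asymptotic formula for the first moment with error term $O(X^{7/8+\epsilon})$.
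\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix a number field $F$ with adele ring $\BA$, and a unitary cuspidal automorphic representation $\pi$ of $\GL_n(\BA)$. The central values $L(\half,\pi\otimes\chi)$ define a function on the set of quadratic Hecke characters $\chi$ of $F$. For $n=2$, the work of Waldspurger (\cite{W91}) and of Friedberg and Hoffstein (\cite{FH95}) shows that this function has infinite support, even with $\chi$ prescribed at finitely many places, unless the root number forces it to vanish. Luo and Ramakrishnan proved in \cite{LR97} that it determines a holomorphic newform of trivial character. This leads to the following problem.

\begin{prob}[Quadratic Twists]\label{prob}
Let $\chi$ run over the quadratic characters with given components at finitely many places. Is $L(\half,\pi\otimes\chi)$ nonzero for infinitely many $\chi$ when the root number allows it? To what extent do these values determine $\pi$?
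\end{prob}

For $n=3$ and $F=\BQ$, the double Dirichlet series attached to this family was continued by Bump, Friedberg and Hoffstein (\cite{BFH04}) and by Diaconu, Goldfeld and Hoffstein (\cite{DGH03}). Chinta and Diaconu used it in \cite{CD05} to prove that Gelbart--Jacquet lifts over $\BQ$ are determined by their twisted central values. Kuan and Lesesvre extended that result to all number fields in \cite{KL20}. For representations that are not Gelbart--Jacquet lifts, their results depend on a hypothesis about an Euler product, and their non-vanishing theorem (\cite[Theorem 5]{KL20}) also assumes that one twist is already known to be nonzero. Hua and Huang (\cite{HH23}) obtained the first moment and the determination theorem unconditionally for Hecke--Maass forms of level one over $\BQ$. If characters of all orders are allowed, non-vanishing over $\BQ$ is due to Luo for $n=3$ (\cite{L05}) and to Radziwi{\l}{\l} and Yang for $n=4$ (\cite{RY23}).

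The purpose of this paper is to solve Problem \ref{prob} for $n=3$, with no condition on the field, the ramification, the central character or the self-duality of $\pi$. We prove that $\gg X^{1/2-\epsilon}$ quadratic characters with the given local components and conductor of norm at most $X$ satisfy $L(\half,\pi\otimes\chi)\neq0$ (Corollary \ref{nv}). We also prove that if the twisted central values of $\pi$ and $\pi'$ are proportional, then either $\pi'\cong\pi$, or $\pi'$ is the contragredient $\wt\pi$ and the central character of $\pi$ is quadratic (Corollary \ref{det}). The second alternative does occur, by the functional equation.

These are the cases of one and two representations in our main result (Theorem \ref{li}), which asserts that {\sl the functional equation accounts for all linear relations among the twisted central values}. It is deduced from an asymptotic formula for the first moment, with error term $O(X^{7/8+\epsilon})$ (Theorem \ref{fm}).

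Two limitations should be stated. Our count of non-vanishing twists is far from a positive proportion. Also, the method gives nothing at the center for $n\geq4$; we refer to \cite[Section 1.4]{HK10} for the difficulty in those degrees.

\subsection{Main ideas of the proof}
To explain the argument, we take $F=\BQ$ and assume that the central character is trivial. The double Dirichlet series of \cite{BFH04} and \cite{DGH03} has the shape
$$
\sum_{d\ \text{squarefree}}\ \sum_{e\geq1}\frac{L(s,\pi\otimes\chi_d)P_{d,e}(s)}{(de^2)^{w}}.
$$
The correction factors $P_{d,e}(s)$ are chosen there so that the series has exact functional equations in both variables. They depend on $\pi$. Hence they must be removed by a sieve before two representations can be compared.

We give up the exact functional equation in $w$. The correction factors then only need to satisfy the functional equation in $s$, and to be close, for $\Re(s)$ large, to the inverse of the Euler factors at the primes dividing $e$. There is enough freedom left to impose
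$$
P_{d,e}(\half)=0\quad\text{for all } e>1.
$$
With this choice the series at $s=\half$ is exactly the generating series of the central values, and no sieve is needed.

The rest follows the pattern of Soundararajan's work on the third moment of quadratic Dirichlet $L$-functions (\cite{So00}). We apply the functional equation in $s$, pass to a dual sum over quadratic characters, and bound that sum by the quadratic large sieve. Over a number field, the dual sum is conveniently produced by Poisson summation over $F^\times/F^{\times2}$, a tool used for counting abelian extensions in \cite{FLN18}. All local calculations then concern functions on the set $\{1,-1,0\}$.

When $\pi$ is not self-dual, the first moment may have two main terms, coming from $\pi$ and $\wt\pi$, and they may cancel. We separate them, and the main terms of different representations, by prescribing $\chi$ at auxiliary primes. Twisted moments play the same role in \cite{LR97}, \cite{CD05} and \cite{HH23}.

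\subsection{Organization}
Section \ref{sec-qc} introduces the families of characters, proves the summation formula, and records the known results that we use. In Section \ref{sec-dds} we define the double Dirichlet series, continue it, and compute its residue. The first moment is evaluated in Section \ref{sec-fm}, and Problem \ref{prob} is treated in Section \ref{sec-li}. Appendix \ref{A} derives the required mean square estimate from the large sieve.

\section{Quadratic Characters and Twisted $L$-functions}\label{sec-qc}

\subsection{Families of quadratic characters}
All cuspidal representations and Hecke characters in this paper are unitary. The trivial character counts as quadratic. We fix a nontrivial character $\psi$ of $F\backslash\BA$. The letter $\Fp$ denotes a finite place, and $q=\RN\Fp$ its norm. If a Hecke character $\mu$ is unramified at $\Fp$, then $\mu(\Fp)$ is its value at a uniformizer. This notation extends multiplicatively to ideals.

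Let $\pi$ be a cuspidal representation of $\GL_3(\BA)$, with central character $\omega=\omega_\pi$. A finite set $S$ of places is called {\sl admissible} for $\pi$ if the ring $\CO_S$ of $S$-integers is principal, and $S$ contains the archimedean places, the places above $2$, the places with $q<13$, and the places where $\pi$ or $\psi$ is ramified. Every finite set of places is contained in an admissible one. From now on $S$ is admissible, and all primes and ideals are integral and prime to $S$.

Put
$$
\CD=F^\times/F^{\times2},\qquad \CG_S=\prod_{v\in S}F_v^\times/F_v^{\times2}.
$$
The Hilbert symbol attaches to $d\in\CD$ the Hecke character $\chi_d=\prod_v(d,\cdot)_v$, and every quadratic character arises once in this way. We write $\Ff_d$ for the product of the primes $\Fp\notin S$ at which $\chi_d$ is ramified, and put $\chi_d(\Fp)=0$ for $\Fp\mid\Ff_d$. For $\eta\in\CG_S$, let $\CD(S,\eta)$ be the set of $d\in\CD$ with image $\eta$. It parameterizes the quadratic characters whose component at each $v\in S$ is $\chi_{\eta,v}=(\eta_v,\cdot)_v$.

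The group $\CG_S$ has order $4^{|S|}$, and the product $(\cdot,\cdot)_S$ of the Hilbert symbols is a non-degenerate pairing on it. The group $U_S=\CO_S^\times/\CO_S^{\times2}$ has order $2^{|S|}$. It injects into $\CG_S$, since $F$ has no unramified quadratic extension that is split at $S$. By Hilbert reciprocity it is isotropic, and hence it is its own annihilator. Each squarefree ideal is equal to $\Ff_d$ for exactly $2^{|S|}$ classes $d$.

\subsection{Poisson summation over square classes}
For a function $\phi$ on $\{1,-1,0\}$, define
\begin{equation}\label{hat}
\wh\phi(\pm1)=\frac{\phi(1)+\phi(-1)}2\pm\phi(0),\qquad
\wh\phi(0)=\frac{\phi(1)-\phi(-1)}2.
\end{equation}
For a function $h$ on $\CG_S$, define $\wh h(n)=2^{-|S|}\sum_{d\in\CG_S}h(d)(d,n)_S$.

\begin{lem}\label{poisson}
Assume that the functions $\phi_\Fp$, for $\Fp\notin S$, satisfy
\begin{equation}\label{summable}
\sum_{\Fp}\big(|\phi_\Fp(1)-1|+|\phi_\Fp(-1)-1|+|\phi_\Fp(0)|\big)<\infty.
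\end{equation}
Then
$$
\sum_{d\in\CD}h(d)\prod_\Fp\phi_\Fp(\chi_d(\Fp))
=\sum_{n\in\CD}\wh h(n)\prod_\Fp\wh\phi_\Fp(\chi_n(\Fp)),
$$
and both sides converge absolutely.
\end{lem}

\begin{proof}
At an odd place $\Fp$, the Hilbert symbol of two units is $1$, and the symbol of a unit $u$ with an element of odd valuation is $\chi_u(\Fp)$. In particular, the two classes of odd valuation have opposite symbols with any element of odd valuation. It follows that
$$
\frac12\sum_{d\in F_\Fp^\times/F_\Fp^{\times2}}\phi(\chi_d(\Fp))(d,n)_\Fp=\wh\phi(\chi_n(\Fp)).
$$
The function $\phi^\circ$ with $\phi^\circ(\pm1)=1$ and $\phi^\circ(0)=0$ is fixed by \eqref{hat}. If $\phi_\Fp=\phi^\circ$ outside a finite set $\Sigma\supset S$, then both sums are supported on $U_\Sigma$, and the assertion is the Poisson formula for the subgroup $U_\Sigma$ of the finite group $\CG_\Sigma$. In general, the functions $\wh\phi_\Fp$ also satisfy \eqref{summable}. Hence we may let $\Sigma$ increase and use dominated convergence on both sides.
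\end{proof}

\subsection{Satake parameters}
For $\Fp\notin S$, let $\alpha_1,\alpha_2,\alpha_3$ be the Satake parameters of $\pi_\Fp$, and put
$$
a=a_\pi(\Fp)=\sum_i\alpha_i,\qquad b=b_\pi(\Fp)=\sum_{i<j}\alpha_i\alpha_j.
$$
Since $\pi_\Fp$ is unitary, the absolute values of the $\alpha_i$ are $r,1,r^{-1}$ for some $r=r_\Fp\geq1$. The same is true of the products $\alpha_i\alpha_j$ with $i<j$. By \cite{LRS99} and \cite{MS04},
\begin{equation}\label{lrs}
r\leq q^{2/5},
\end{equation}
and at every place $v$ the factor $L(s,\pi_v)$ is holomorphic for $\Re(s)>\frac25$. Since $r\leq|a|+2$, the absolute convergence of $L^S(s,\pi\times\wt\pi)$ (\cite{JS81}) gives
\begin{equation}\label{rs}
\sum_\Fp r^2q^{-\sigma}<\infty\qquad(\sigma>1).
\end{equation}

Let $\pi'$ be another cuspidal representation of $\GL_3(\BA)$, unramified outside $S$. By \eqref{lrs} and \eqref{rs}, the higher prime powers contribute a bounded amount to $\log L^S(s,\pi\times\wt{\pi}')$ as $s\to1^+$. This $L$-function has a pole at $s=1$ exactly when $\pi\cong\pi'$ (\cite{JS81}). Therefore
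\begin{equation}\label{orth}
\sum_\Fp\frac{|a_\pi(\Fp)-a_{\pi'}(\Fp)|^2}{q}=\infty\qquad\text{if }\pi\not\cong\pi'.
\end{equation}

\subsection{Twisted $L$-functions}
Let $\sigma$ be a cuspidal representation of $\GL_m(\BA)$, with $m=1$ or $3$, which is unramified outside $S$. For $\Fp\mid\Ff_d$ one has
$$
\varepsilon(s,\sigma_\Fp\otimes\chi_{d,\Fp},\psi_\Fp)
=\omega_\sigma(\Fp)q^{m(1/2-s)}\varepsilon(\half,\chi_{d,\Fp},\psi_\Fp)^m.
$$
The global root number of $\chi_d$ is $1$. Hence for $d\in\CD(S,\eta)$ the functional equation reads
\begin{equation}\label{fe}
L^S(s,\sigma\otimes\chi_d)=\gamma(s,\sigma,\eta)\,\omega_\sigma(\Ff_d)\,\RN\Ff_d^{\,m(1/2-s)}L^S(1-s,\wt\sigma\otimes\chi_d),
\end{equation}
where
\begin{equation}\label{gamma}
\gamma(s,\sigma,\eta)=\prod_{v\in S}\gamma(s,\sigma_v\otimes\chi_{\eta,v},\psi_v)\,\varepsilon(\half,\chi_{\eta,v},\psi_v)^{-m}.
\end{equation}
This factor is holomorphic for $\Re(s)<\frac35$, has polynomial growth on closed vertical strips in that half-plane, and is nonzero at $s=\half$. For $m=3$, the function $L^S(s,\sigma\otimes\chi_d)$ is entire and has polynomial growth on vertical strips.

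The following estimate will be proved in Appendix \ref{A}. Here and below, $c$ denotes a constant that may change from line to line. Implied constants may depend on $F$, $S$, $\epsilon$ and the fixed representations.

\begin{prop}[Mean Square]\label{ms}
For $\half\leq\Re(s)\leq3$, $Y\geq1$ and $\epsilon>0$,
$$
\sum_{d\in\CD,\ \RN\Ff_d\leq Y}|L^S(s,\pi\otimes\chi_d)|^2\ll Y^{3/2+\epsilon}(1+|s|)^c.
$$
\end{prop}

\subsection{The symmetric square}\label{sec-sym}
Since $\wedge^2\pi=\wt\pi\otimes\omega$, we have
$$
L^S(s,\pi,\sym^2)=\frac{L^S(s,\pi\times\pi)}{L^S(s,\wt\pi\otimes\omega)}.
$$
By \cite{JS81} and \cite{Sh81}, this function has no zero on the line $\Re(s)=1$. It has a pole at $s=1+i\tau$, necessarily simple, exactly when $\wt\pi\cong\pi\otimes|\cdot|^{i\tau}$. By Bump and Ginzburg (\cite{BG92}; see also \cite{T15}), it has at most two poles, and they lie on the lines $\Re(s)=0$ and $\Re(s)=1$. It has polynomial growth on vertical strips away from its poles. Indeed, the numerator and the denominator have finite order (\cite{GS01}), so this follows from their functional equations and the Phragm\'en--Lindel\"of principle.

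\section{A Double Dirichlet Series}\label{sec-dds}

\subsection{Correction factors}
We use the variable $x=s-\half$. For $\Fp\notin S$ and $\xi\in\{1,-1,0\}$, put
$$
\ell(x,\pi,\xi)=\ell_\Fp(x,\pi,\xi)=\prod_{i=1}^3(1-\xi\alpha_iq^{-1/2-x}).
$$
For $\xi=\chi_d(\Fp)$, this is the inverse of the Euler factor of $L^S(\half+x,\pi\otimes\chi_d)$. For $k\geq1$, define
\begin{align*}
Q_k(x,\pi,\xi)&=\ell(x,\pi,\xi)+\omega(\Fp)^{2k}q^{-6kx}\ell(-x,\wt\pi,\xi),\\
P_k(x,\pi,\xi)&=Q_k(x,\pi,\xi)-q^{-3kx}Q_k(0,\pi,\xi),\\
R_k(x,\pi,\xi)&=P_k(x,\pi,\xi)-\ell(x,\pi,\xi).
\end{align*}

\begin{lem}\label{corr}
The following hold.
\begin{enumerate}
\item $P_k(0,\pi,\xi)=0$.
\item $P_k(-x,\pi,\xi)=\omega(\Fp)^{2k}q^{6kx}P_k(x,\wt\pi,\xi)$.
\item $|R_k(x,\pi,\xi)|$ is at most $24q^{-3k\Re(x)}$ if $\Re(x)\geq0$, and at most $24q^{-6k\Re(x)}$ if $\Re(x)\leq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear. The identity in Part (2) holds for $Q_k$ by inspection. Its case $x=0$ shows that it also holds for $q^{-3kx}Q_k(0,\pi,\xi)$. For Part (3), the bound $r\leq q^{1/2}$ gives $|Q_k(0,\pi,\xi)|\leq16$ and $|\ell(-x,\wt\pi,\xi)|\leq8\max(1,q^{3\Re(x)})$.
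\end{proof}

For $d\in\CD(S,\eta)$ and an ideal $\Fe$, define the entire function
$$
\Lambda(x,\pi;d,\Fe)=L^S(\half+x,\pi\otimes\chi_d)\prod_{\Fp^k\|\Fe}P_k(x,\pi,\chi_d(\Fp)).
$$
By Lemma \ref{corr} and \eqref{fe},
\begin{equation}\label{center}
\Lambda(0,\pi;d,\Fe)=
\begin{cases}
L^S(\half,\pi\otimes\chi_d)&\text{if }\Fe=(1),\\
0&\text{otherwise,}
\end{cases}
\end{equation}
and
\begin{equation}\label{feLambda}
\Lambda(-x,\pi;d,\Fe)=\gamma(\half-x,\pi,\eta)\,\omega(\Ff_d\Fe^2)\,\RN(\Ff_d\Fe^2)^{3x}\Lambda(x,\wt\pi;d,\Fe).
\end{equation}
Let $\mu$ be a Hecke character unramified outside $S$. Our double Dirichlet series is
\begin{equation}\label{Z}
Z(x,w;\pi,\mu)=\sum_{d\in\CD(S,\eta)}\sum_{\Fe}\frac{\Lambda(x,\pi;d,\Fe)\,\mu(\Ff_d\Fe^2)}{\RN(\Ff_d\Fe^2)^{w}}.
\end{equation}
The $P_k$ are uniformly bounded for $\Re(x)\geq0$. Hence \eqref{Z} converges absolutely for $\Re(x)>\half$ and $\Re(w)>1$.

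\subsection{Local calculation}
Fix $\Fp\notin S$, and suppress $x$ and $\pi$ from the notation. Put $y=\mu(\Fp)q^{-w}$. Define $u^\pm$, $\delta(\xi)$ and $\delta^\pm$ by
$$
\frac1{\ell(\pm1)}=1+u^+\pm u^-,\quad
\delta(\xi)=\frac1{\ell(\xi)}\sum_{k\geq1}R_k(\xi)y^{2k},\quad
\delta(\pm1)=\delta^+\pm\delta^-.
$$
For $\Re(x)\geq-\frac1{12}$, we have $|\alpha_iq^{-1/2-x}|\leq q^{-1/60}$ by \eqref{lrs}. In this range $\ell(\xi)^{-1}$ is therefore bounded, and
\begin{equation}\label{u}
u^+\ll r^2q^{-1-2\Re(x)},\qquad u^-=aq^{-1/2-x}+O(r^3q^{-3/2-3\Re(x)}).
\end{equation}
By Lemma \ref{corr}, the functions $\delta(\xi)$ are holomorphic and satisfy
\begin{equation}\label{delta}
\delta(\xi)\ll q^{-\Re(2w+3x)}\qquad\text{if }\Re(x)\geq0\text{ and }\Re(2w+3x)\geq1.
\end{equation}

Summing over $\Fe$ in \eqref{Z}, we obtain $Z=\sum_{d\in\CD(S,\eta)}\prod_\Fp\phi_\Fp(\chi_d(\Fp))$, where
$$
\phi_\Fp(\pm1)=\frac1{\ell(\pm1)}+\frac{y^2}{1-y^2}+\delta(\pm1),\qquad
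\phi_\Fp(0)=\frac{y}{1-y^2}+y\delta(0).
$$
From \eqref{hat} we find that $\wh\phi_\Fp(0)=u^-+\delta^-$ and
$$
\wh\phi_\Fp(\pm1)=\frac1{1\mp y}+u^++\delta^+\pm y\delta(0).
$$
Put $\beta_\Fp(\xi)=(1-\xi y)\wh\phi_\Fp(\xi)$. Then $\beta_\Fp(\pm1)=A\pm B$ and $\beta_\Fp(0)=C$, where
\begin{equation}\label{ABC}
\begin{aligned}
A&=1+u^++\delta^+-y^2\delta(0),\\
B&=y\,(\delta(0)-u^+-\delta^+),\\
C&=u^-+\delta^-.
\end{aligned}
\end{equation}
These functions have no poles at $y=\pm1$. This is the purpose of the first term of $Q_k$, and it allows us to cross the line $\Re(w)=0$.

\subsection{Continuation in the second variable}
We call $\mu$ {\sl polar} if $\mu|\cdot|^{it}=\chi_{n_0}$ for some $t\in\BR$ and $n_0\in\CD$. The pair $(t,n_0)$ is then unique, and $\Ff_{n_0}=(1)$. Put
$$
\kappa_S=2^{-|S|}\Res_{w=1}\zeta_F^S(w)
$$
and
\begin{equation}\label{R}
\CR(x,\pi)=\prod_{\Fp\notin S}\Big(1+(1-q^{-1})\big(u^++\delta^++q^{-1}\delta(0)\big)\Big),
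\end{equation}
where the $\delta(\xi)$ in \eqref{R} are evaluated at $y^2=q^{-2}$.

\begin{prop}\label{cont}
Let $\Re(x)=3$. Then $Z(x,w;\pi,\mu)$ continues meromorphically to the strip $-\half\leq\Re(w)\leq2$. It is holomorphic there unless $\mu$ is polar. In that case its only singularity is an at most simple pole at $w=1+it$, with residue
$$
\kappa_S\,(\eta,n_0)_S\,\CR(x,\pi).
$$
Away from this point it is $O((1+|w|)^c)$, uniformly in $x$.
\end{prop}

\begin{proof}
For $\Re(w)>1$, the functions $\phi_\Fp$ satisfy \eqref{summable}. Lemma \ref{poisson}, applied to the characteristic function $h$ of $\eta$, gives
\begin{equation}\label{Z2}
Z(x,w;\pi,\mu)=2^{-|S|}\sum_{n\in\CD}(\eta,n)_S\,L^S(w,\mu\chi_n)\prod_\Fp\beta_\Fp(\chi_n(\Fp)).
\end{equation}
In the strip we have $|y|\leq q^{1/2}$. By \eqref{lrs}, \eqref{u} and \eqref{delta}, we also have $u^+\ll q^{-6}$, $u^-\ll q^{-3}$ and $\delta(\xi)\ll q^{-8}$. Hence $A-1$, $B$ and $C$ are $O(q^{-3})$, and the product in \eqref{Z2} is $O(\RN\Ff_n^{-3+\epsilon})$. By the convexity bound, $L^S(w,\mu\chi_n)\ll\RN\Ff_n^{3/2}(1+|w|)^c$ away from its possible pole. Thus \eqref{Z2} gives the continuation and the bound.

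A pole can only come from the term $n=n_0$, whose $L$-function is $\zeta_F^S(w-it)$. At $w=1+it$ we have $\chi_{n_0}(\Fp)y=q^{-1}$. Then $A+\chi_{n_0}(\Fp)B$ is the Euler factor in \eqref{R}.
\end{proof}

\subsection{The dual expansion}
When $\Re(w)$ is negative, a second application of Lemma \ref{poisson} continues the series in $x$.

\begin{prop}\label{dual}
Let $0<\epsilon<\frac1{12}$ and $\Re(w)=-\frac14-\epsilon$. Then $Z(x,w;\pi,\mu)$ extends from the line $\Re(x)=3$ to a holomorphic function on the strip $\frac34+2\epsilon\leq\Re(x)\leq3$, where it is $O((1+|x|+|w|)^c)$.
\end{prop}

\begin{proof}
First take $\Re(x)=3$. We apply \eqref{fe} with $m=1$ to each $L$-function in \eqref{Z2}, and expand $L^S(1-w,\mu^{-1}\chi_n)$ as an Euler product. With $y_*=(qy)^{-1}$, this gives
$$
Z(x,w;\pi,\mu)=\sum_{n\in\CD}h_w(n)\prod_\Fp\phi^*_\Fp(\chi_n(\Fp)),
$$
where $h_w(n)=2^{-|S|}(\eta,n)_S\,\gamma(w,\mu,n)$ for $n\in\CG_S$, and
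$$
\phi^*_\Fp(\pm1)=\frac{A\pm B}{1\mp y_*},\qquad \phi^*_\Fp(0)=q^{1/2}yC.
$$
We have $|y|=q^{1/4+\epsilon}$ and $|y_*|=q^{-5/4-\epsilon}$. By the bounds in the proof of Proposition \ref{cont}, the $\phi^*_\Fp$ satisfy \eqref{summable}. Their transforms are
\begin{equation}\label{dualhat}
\wh{\phi^*_\Fp}(\pm1)=\frac{A+By_*}{1-y_*^2}\pm q^{1/2}yC,\qquad
\wh{\phi^*_\Fp}(0)=\frac{B+Ay_*}{1-y_*^2}.
\end{equation}
Put
$$
\theta_\Fp(\xi)=\wh{\phi^*_\Fp}(\xi)\prod_{i=1}^3\big(1-\xi\alpha_i\mu(\Fp)q^{-x-w}\big).
$$
Since $\Re(x+w)>1$, Lemma \ref{poisson} yields
\begin{equation}\label{Z3}
Z(x,w;\pi,\mu)=\sum_{d\in\CD}\wh{h_w}(d)\,L^S(x+w,\pi\otimes\mu\chi_d)\prod_\Fp\theta_\Fp(\chi_d(\Fp)).
\end{equation}

We claim that \eqref{Z3} converges throughout the strip. There, \eqref{lrs}, \eqref{u} and \eqref{delta} give
$$
\delta(\xi)\ll q^{-\frac74-4\epsilon},\qquad u^+\ll q^{-\frac{17}{10}-4\epsilon},\qquad
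u^-=aq^{-\frac12-x}+O(q^{-\frac74-4\epsilon}).
$$
Substituting in \eqref{ABC}, we obtain $A=1+O(q^{-5/4})$, $B\ll q^{-29/20}$, and
$$
q^{1/2}yC=a\mu(\Fp)q^{-x-w}+O(q^{-1-3\epsilon}).
$$
It follows from \eqref{dualhat} that
$$
\wh{\phi^*_\Fp}(\pm1)=1\pm a\mu(\Fp)q^{-x-w}+O(q^{-1-3\epsilon}),\qquad
\wh{\phi^*_\Fp}(0)\ll q^{-5/4-\epsilon}.
$$
The terms that are linear in $q^{-x-w}$ cancel in $\theta_\Fp(\pm1)$. As $\Re(x+w)\geq\half+\epsilon$, we conclude that
$$
\theta_\Fp(\pm1)=1+O(r^2q^{-1-2\epsilon}),\qquad\theta_\Fp(0)\ll q^{-5/4-\epsilon}.
$$
By \eqref{rs}, the product in \eqref{Z3} is holomorphic in the strip and is $O(\RN\Ff_d^{-5/4-\epsilon/2})$.

There are $O(Y)$ classes $d$ with $\RN\Ff_d\leq Y$. Proposition \ref{ms} for $\pi\otimes\mu$ and the Cauchy--Schwarz inequality therefore give
$$
\sum_{\RN\Ff_d\leq Y}|L^S(x+w,\pi\otimes\mu\chi_d)|\ll Y^{5/4+\epsilon/4}(1+|x|+|w|)^c.
$$
Finally, $\wh{h_w}(d)\ll(1+|w|)^c$. Summing over dyadic ranges of $\RN\Ff_d$, we see that \eqref{Z3} converges locally uniformly in the strip and obeys the stated bound.
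\end{proof}

\subsection{The residue}
It remains to relate the Euler product \eqref{R} to the symmetric square.

\begin{prop}\label{res}
We have
$$
\CR(x,\pi)=L^S(1+2x,\pi,\sym^2)\,H^S(x,\pi),
$$
where $H^S(x,\pi)$ is holomorphic and bounded for $\Re(x)\geq-\frac1{12}$. Its value at $x=0$ is the absolutely convergent product
$$
H^S(\pi)=\prod_{\Fp\notin S}\Big(1-\frac1q\Big)\Big(1+\frac bq+\frac1q\prod_{i}\Big(1-\frac{\alpha_i^2}q\Big)\Big)\prod_{i<j}\Big(1-\frac{\alpha_i\alpha_j}q\Big),
$$
and $H^S(\pi)\neq0$.
\end{prop}

\begin{proof}
Let $\Re(x)\geq-\frac1{12}$ and put $z=q^{-1-2x}$, so that $|z|\leq q^{-5/6}$. At $y^2=q^{-2}$, Lemma \ref{corr} gives $\delta(\xi)\ll q^{-3/2}$. By \eqref{u}, the Euler factor in \eqref{R} is thus $1+u^++O(r^2q^{-3/2})$. From the definition of $u^+$,
\begin{equation}\label{uplus}
1+u^+=\frac{1+bz}{\prod_i(1-\alpha_i^2z)}.
\end{equation}
The inverse $\prod_{i\leq j}(1-\alpha_i\alpha_jz)$ of the symmetric square factor is bounded. Its product with \eqref{uplus} is
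$$
(1+bz)\prod_{i<j}(1-\alpha_i\alpha_jz)=1+O(r^2|z|^2).
$$
Hence the Euler factor of $H^S(x,\pi)$ is $1+O(r^2q^{-3/2})$, and the first assertion follows from \eqref{rs}.

At $x=0$ we have $R_k=-\ell$, so that $\delta(\xi)=-q^{-2}/(1-q^{-2})$ for every $\xi$. The Euler factor in \eqref{R} becomes $(1-q^{-1})(1+u^++q^{-1})$. Together with \eqref{uplus}, this gives the formula for $H^S(\pi)$. None of its factors vanishes. For the middle one, this is because
$$
|b|+\prod_i\Big|1-\frac{\alpha_i^2}q\Big|\leq q^{2/5}+10<q
$$
for $q\geq13$.
\end{proof}

\section{The First Moment}\label{sec-fm}

\subsection{The asymptotic formula}
Define
$$
M^S(\pi)=\kappa_SH^S(\pi)\cdot
\begin{cases}
L^S(1,\pi,\sym^2)&\text{if }\pi\not\cong\wt\pi,\\[2pt]
\frac32\Res_{s=1}L^S(s,\pi,\sym^2)&\text{if }\pi\cong\wt\pi.
\end{cases}
$$
This number does not depend on $\eta$. It is nonzero by Section \ref{sec-sym} and Proposition \ref{res}. If the central character is polar, say $\omega|\cdot|^{it}=\chi_{n_0}$, we also put
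\begin{equation}\label{sign}
\varepsilon(\pi,\eta)=(\eta,n_0)_S\,\gamma(\half,\pi,\eta).
\end{equation}
In that case Hilbert reciprocity gives $\chi_{n_0}(\Ff_d)=(\eta,n_0)_S$ for $d\in\CD(S,\eta)$, and \eqref{fe} becomes
\begin{equation}\label{relation}
L^S(\half,\pi\otimes\chi_d)=\varepsilon(\pi,\eta)\,\RN\Ff_d^{\,it}\,L^S(\half,\wt\pi\otimes\chi_d).
\end{equation}

Fix a smooth compactly supported function $W\colon(0,\infty)\to\BC$, with Mellin transform $\wt W(z)=\int_0^\infty W(u)u^{z-1}\ud u$, and set
$$
\CS(X)=\sum_{d\in\CD(S,\eta)}L^S(\half,\pi\otimes\chi_d)\,W\Big(\frac{\RN\Ff_d}X\Big).
$$

\begin{thm}[First Moment]\label{fm}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_3(\BA)$, let $S$ be admissible for $\pi$, and let $\eta\in\CG_S$. The following hold for $X\geq2$ and every $\epsilon>0$.
\begin{enumerate}
\item If $\pi$ is not self-dual, then
\begin{multline*}
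\CS(X)=M^S(\pi)\wt W(1)X\\
+\varepsilon(\pi,\eta)M^S(\wt\pi)\wt W(1+it)X^{1+it}+O(X^{7/8+\epsilon}),
\end{multline*}
where the second term is present only if $\omega$ is polar.
\item If $\pi$ is self-dual, then there is a constant $M'$ independent of $X$ such that
$$
\CS(X)=M^S(\pi)\wt W(1)X\log X+M'X+O(X^{7/8+\epsilon}).
$$
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{fm}}
Let $G(x)$ be the product of $e^{x^2}$ and a polynomial, with $G(0)=1$. For a pair $(d,\Fe)$, write $N=\RN(\Ff_d\Fe^2)$. We apply the residue theorem to $G(x)\Lambda(x,\pi;d,\Fe)N^{3x/2}/x$ on the strip $|\Re(x)|\leq3$, and use \eqref{feLambda} on the left edge. The result is
\begin{multline*}
\Lambda(0,\pi;d,\Fe)=\frac1{2\pi i}\int_{(3)}\Big(G(x)\Lambda(x,\pi;d,\Fe)\\
+G^*(x)\,\omega(\Ff_d\Fe^2)\Lambda(x,\wt\pi;d,\Fe)\Big)N^{3x/2}\frac{\ud x}x,
\end{multline*}
where
$$
G^*(x)=G(-x)\gamma(\half-x,\pi,\eta).
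$$
The function $G^*$ is holomorphic for $\Re(x)\geq-\frac1{12}$, and decays rapidly on vertical strips there.

We multiply by $W(N/X)$ and sum over $d\in\CD(S,\eta)$ and all $\Fe$. By \eqref{center}, the left hand side becomes $\CS(X)$. By Mellin inversion,
\begin{multline}\label{double}
\CS(X)=\frac1{(2\pi i)^2}\int_{(3)}\int_{(2)}\Big(G(x)Z(x,w;\pi,1)+G^*(x)Z(x,w;\wt\pi,\omega)\Big)\\
\times\wt W(w+\tfrac32x)\,X^{w+3x/2}\ud w\,\frac{\ud x}x.
\end{multline}
On vertical strips, $G(x)\wt W(w+\frac32x)$ and $G^*(x)\wt W(w+\frac32x)$ decay faster than any power of $1+|x|+|w|$. This justifies the contour shifts below.

We may assume that $\epsilon<\frac1{12}$. By Proposition \ref{cont}, we move the inner integral to $\Re(w)=-\frac14-\epsilon$. In the resulting double integral we move $x$ to the line $\Re(x)=\frac34+2\epsilon$, which Proposition \ref{dual} permits. That integral is then $O(X^{7/8+2\epsilon})$. The residues crossed in the first shift contribute
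\begin{equation}\label{I1}
\frac{\kappa_S}{2\pi i}\int_{(3)}G(x)\CR(x,\pi)\wt W(1+\tfrac32x)X^{1+3x/2}\frac{\ud x}x
\end{equation}
and, if $\omega$ is polar, also
\begin{equation}\label{I2}
\frac{\kappa_S(\eta,n_0)_S}{2\pi i}\int_{(3)}G^*(x)\CR(x,\wt\pi)\wt W(1+it+\tfrac32x)X^{1+it+3x/2}\frac{\ud x}x.
\end{equation}
By Proposition \ref{res} and Section \ref{sec-sym}, both integrals can be moved to $\Re(x)=-\frac1{12}$, where they are $O(X^{7/8})$. It remains to compute the residues crossed in this last shift.

Assume first that $\pi$ is not self-dual. If $\wt\pi\cong\pi\otimes|\cdot|^{i\tau}$ for some $\tau\neq0$, we take $G(x)=(1+4x^2/\tau^2)e^{x^2}$. This cancels the poles of $\CR(x,\pi)$ and $\CR(x,\wt\pi)$ at $\pm i\tau/2$. Otherwise we take $G(x)=e^{x^2}$. In both cases the only pole is at $x=0$, and the residues of \eqref{I1} and \eqref{I2} are the two main terms in Part (1).

Assume now that $\pi$ is self-dual. Then $\omega$ is quadratic, $t=0$, and the only pole of $\CR(x,\pi)$ is a simple one at $x=0$. Its residue is $M^S(\pi)/(3\kappa_S)$. The main term is
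$$
\kappa_S\Res_{x=0}\Big(\big(G(x)+(\eta,n_0)_SG^*(x)\big)\frac{\CR(x,\pi)}x\,\wt W(1+\tfrac32x)X^{1+3x/2}\Big).
$$
It has the form
$$
\frac{1+\varepsilon(\pi,\eta)}2\,M^S(\pi)\wt W(1)X\log X+M'X.
$$
If $G(x)$ is replaced by $(1+x)G(x)$, then $G^*(x)$ is replaced by $(1-x)G^*(x)$, and the main term changes by
$$
\frac{1-\varepsilon(\pi,\eta)}3\,M^S(\pi)\wt W(1)X.
$$
Since $\CS(X)$ does not depend on $G$, and $W$ is arbitrary, we must have $\varepsilon(\pi,\eta)=1$. This proves Part (2). \qed

\section{Linear Independence of Central Values}\label{sec-li}

\subsection{Auxiliary primes}
Let $T$ be a finite set of primes outside $S$. To a cuspidal representation $\pi$ we attach the function on $\{\pm1\}^T$ given by
$$
v_T(\pi)(\xi)=\prod_{\Fp\in T}\ell_\Fp(0,\pi,\xi_\Fp)^{-1}.
$$
It is the tensor product, over $\Fp\in T$, of nonzero vectors $v_\Fp(\pi)\in\BC^2$.

\begin{lem}\label{sep}
Let $\Pi$ be a finite set of pairwise non-isomorphic cuspidal representations of $\GL_3(\BA)$, all unramified outside $S$. Then there is a set $T$ such that the functions $v_T(\pi)$, $\pi\in\Pi$, are linearly independent.
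\end{lem}

\begin{proof}
We have
$$
\ell_\Fp(0,\pi,\pm1)=\Big(1+\frac bq\Big)\mp q^{-1/2}\Big(a+\frac{\omega(\Fp)}q\Big).
$$
Let $\pi$ and $\pi'$ be distinct members of $\Pi$. If $v_\Fp(\pi)$ and $v_\Fp(\pi')$ are proportional, then, in the evident notation,
$$
\Big(a+\frac{\omega(\Fp)}q\Big)\Big(1+\frac{b'}q\Big)=\Big(a'+\frac{\omega'(\Fp)}q\Big)\Big(1+\frac bq\Big).
$$
By \eqref{lrs}, this implies that $a-a'\ll rr'/q\leq q^{-1/5}$. In view of \eqref{orth}, the two vectors are not proportional for infinitely many $\Fp$.

For each ordered pair $(\pi,\pi')$ choose such a prime $\Fp(\pi,\pi')$, with all choices distinct. Let $T$ be the set of these primes, and fix $\pi\in\Pi$. At each $\Fp(\pi,\pi')$, take a linear form that vanishes on $v_\Fp(\pi')$ but not on $v_\Fp(\pi)$. At each remaining prime of $T$, take any linear form that does not vanish on $v_\Fp(\pi)$. The tensor product of these forms is nonzero on $v_T(\pi)$ and vanishes on all other $v_T(\pi')$.
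\end{proof}

\subsection{The main theorem}
If $\omega_\pi$ is quadratic, then \eqref{relation} is a linear relation between the central values of $\pi$ and $\wt\pi$ on $\CD(S,\eta)$. We now show that there are no other relations.

\begin{thm}[Linear Independence]\label{li}
Let $\pi_1,\dots,\pi_k$ be pairwise non-isomorphic unitary cuspidal automorphic representations of $\GL_3(\BA)$. Assume that $\pi_j\not\cong\wt\pi_i$ whenever $i\neq j$ and $\omega_{\pi_i}^2=1$. Let $S$ be admissible for all $\pi_i$, let $\eta\in\CG_S$, and let $c_1,\dots,c_k$ be complex numbers that are not all zero. Then for every $\epsilon>0$ and all sufficiently large $X$,
$$
\#\Big\{d\in\CD(S,\eta):\ \RN\Ff_d\leq X,\ \ \sum_{i=1}^kc_iL^S(\half,\pi_i\otimes\chi_d)\neq0\Big\}\gg X^{1/2-\epsilon}.
$$
\end{thm}

\begin{proof}
We may assume that all $c_i$ are nonzero. Denote the linear combination by $f(d)$. Choose $T$ as in Lemma \ref{sep} for the set of isomorphism classes of the $\pi_i$ and the $\wt\pi_i$, and put $\Sigma=S\cup T$. For $\xi\in\{\pm1\}^T$, let $\eta_\xi\in\CG_\Sigma$ be the class for which
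$$
\CD(\Sigma,\eta_\xi)=\{d\in\CD(S,\eta):\chi_d(\Fp)=\xi_\Fp\text{ for all }\Fp\in T\}.
$$
On this set, $\Ff_d$ is the same for $S$ and for $\Sigma$, and
$$
L^S(\half,\pi_i\otimes\chi_d)=v_T(\pi_i)(\xi)\,L^\Sigma(\half,\pi_i\otimes\chi_d).
$$
All data are unramified at $T$. Hence if $\omega_{\pi_i}^2=1$, then \eqref{gamma} and \eqref{sign} give
\begin{equation}\label{signT}
v_T(\pi_i)(\xi)\,\varepsilon(\pi_i,\eta_\xi)=\varepsilon(\pi_i,\eta)\,v_T(\wt\pi_i)(\xi).
\end{equation}

Choose $W$ supported in $(0,1)$ such that $\wt W(1)=1$, and $\wt W(1+it)=0$ for each of the finitely many $t\neq0$ for which some $\omega_{\pi_i}|\cdot|^{it}$ is quadratic. Such a function is obtained by applying the operators $u\frac{\ud}{\ud u}+1+it$ to a non-negative bump function and rescaling. We apply Theorem \ref{fm}, with the set $\Sigma$, to
$$
\CS_\xi(X)=\sum_{d\in\CD(\Sigma,\eta_\xi)}f(d)\,W\Big(\frac{\RN\Ff_d}X\Big).
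$$

If some $\pi_i$ is self-dual, then
$$
\CS_\xi(X)=X\log X\sum_{\pi_i\cong\wt\pi_i}c_iM^\Sigma(\pi_i)\,v_T(\pi_i)(\xi)+O(X).
$$
By the choice of $T$, the coefficient of $X\log X$ is nonzero for some $\xi$.

If no $\pi_i$ is self-dual, then \eqref{signT} shows that $\CS_\xi(X)/X$ tends to
$$
\sum_{i=1}^kc_iM^\Sigma(\pi_i)\,v_T(\pi_i)(\xi)
+\sum_{\omega_{\pi_i}^2=1}c_i\,\varepsilon(\pi_i,\eta)M^\Sigma(\wt\pi_i)\,v_T(\wt\pi_i)(\xi).
$$
By assumption, the representations occurring in these two sums are pairwise non-isomorphic. The coefficients do not depend on $\xi$, and those in the first sum are nonzero. Hence the limit is nonzero for some $\xi$.

In both cases we have found $\xi$ with $|\CS_\xi(X)|\gg X$ for all large $X$. Let $K(X)$ be the cardinality in the theorem. The Cauchy--Schwarz inequality and Proposition \ref{ms} give
$$
X^2\ll K(X)\sum_{\RN\Ff_d\leq X}|f(d)|^2\ll K(X)X^{3/2+\epsilon},
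$$
which is the desired bound.
\end{proof}

\subsection{Solution of Problem \ref{prob} for $\GL_3$}
Let $S_0$ be any finite set of places, and fix a quadratic character of $F_v^\times$ for each $v\in S_0$. Let $\mathcal X(X)$ be the set of quadratic Hecke characters that have these local components and whose conductor has norm at most $X$.

We enlarge $S_0$ to an admissible set $S$, and extend the local conditions to a class $\eta\in\CG_S$. For $d\in\CD(S,\eta)$, the conductor of $\chi_d$ is a fixed multiple of $\Ff_d$. The local factors at $S$ are finite and nonzero at $s=\half$. Thus $L(\half,\pi\otimes\chi_d)$ is a fixed nonzero multiple of $L^S(\half,\pi\otimes\chi_d)$, whether or not the archimedean factors are included. The cases $k=1$ and $k=2$ of Theorem \ref{li} now read as follows.

\begin{cor}[Non-vanishing]\label{nv}
For every unitary cuspidal automorphic representation $\pi$ of $\GL_3(\BA)$, every $\epsilon>0$, and all sufficiently large $X$,
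$$
\#\{\chi\in\mathcal X(X):L(\half,\pi\otimes\chi)\neq0\}\gg X^{1/2-\epsilon}.
$$
\end{cor}

\begin{cor}[Determination]\label{det}
Let $\pi$ and $\pi'$ be unitary cuspidal automorphic representations of $\GL_3(\BA)$. Assume that there are $\lambda\in\BC$ and $\theta<\half$ such that, for every $X\geq1$,
$$
L(\half,\pi\otimes\chi)=\lambda\,L(\half,\pi'\otimes\chi)
$$
for all but $O(X^\theta)$ characters $\chi\in\mathcal X(X)$. Then either $\pi'\cong\pi$, or $\pi'\cong\wt\pi$ and $\omega_\pi^2=1$.
\end{cor}

Since $\pi$ may be replaced by $\pi\otimes|\cdot|^{i\tau}$, Corollary \ref{nv} also holds at every other point of the critical line.

\appendix

\section{The Mean Square Estimate}\label{A}

This appendix proves Proposition \ref{ms}. The argument is standard. We include it to make clear that \eqref{lrs} and \eqref{rs} suffice in place of the Ramanujan conjecture.

We use the quadratic large sieve of Heath-Brown (\cite{HB95}), as extended to number fields by Goldmakher and Louvel (\cite[Theorem 1.1]{GL13}). For complex numbers $\lambda_\Fb$ supported on squarefree ideals, it states that
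\begin{equation}\label{ls}
\sum_{\RN\Ff_d\leq Y}\Big|\sum_{\RN\Fb\leq R}\lambda_\Fb\chi_d(\Fb)\Big|^2\ll(YR)^\epsilon(Y+R)\sum_\Fb|\lambda_\Fb|^2.
\end{equation}
In \cite{GL13}, one quadratic character is attached to each squarefree ideal. The form \eqref{ls} follows, because $\chi_d$ differs from the character attached to $\Ff_d$ by one of the finitely many quadratic characters unramified outside $S$.

Write $L^S(s,\pi)=\sum_\Fn a(\Fn)\RN\Fn^{-s}$, and let $\|\cdot\|$ denote the $\ell^2$-norm over the classes $d$ with $\RN\Ff_d\leq Y$. Every $\Fn$ is uniquely a product $\Fb\Fm$ of coprime ideals, with $\Fb$ squarefree and $\Fm$ squarefull. Since $|a(\Fp^k)|\leq(k+1)^2r^k$, it follows from \eqref{lrs} and \eqref{rs} that the Euler products
$$
\sum_{\Fb}\frac{|a(\Fb)|^2}{\RN\Fb^{1+\epsilon}}\qquad\text{and}\qquad\sum_{\Fm}\frac{|a(\Fm)|}{\RN\Fm^{1/2+\epsilon}}
$$
converge. We apply the triangle inequality to the sum over $\Fm$, and \eqref{ls} to the sum over $\Fb$. This gives, for $\Re(z)\geq\half$,
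\begin{equation}\label{poly}
\Big\|\sum_{\RN\Fn\leq R}\frac{a(\Fn)\chi_d(\Fn)}{\RN\Fn^{z}}\Big\|^2\ll(YR)^\epsilon(Y+R).
\end{equation}
The same bound holds for $\wt\pi$.

Let $\Re(s)=\half$ and $d\in\CD(S,\eta)$. By \eqref{fe} and the residue theorem,
\begin{multline*}
L^S(s,\pi\otimes\chi_d)=\frac1{2\pi i}\int_{(1)}\Big(L^S(s+u,\pi\otimes\chi_d)\\
+\gamma(s-u,\pi,\eta)\,\omega(\Ff_d)\,\RN\Ff_d^{\,3(1/2-s)}L^S(1-s+u,\wt\pi\otimes\chi_d)\Big)
\RN\Ff_d^{\,3u/2}e^{u^2}\frac{\ud u}u.
\end{multline*}
On each line $\Re(u)=\sigma>0$, Stirling's formula gives
$$
\gamma(s-u,\pi,\eta)\ll_\sigma(1+|s|+|u|)^{3[F:\BQ]\sigma}.
$$
We expand both Dirichlet series, and split them at
$$
R=Y^{3/2+\epsilon}(1+|s|)^{3[F:\BQ]+1}.
$$
The terms with $\RN\Fn>R$ contribute $O(1)$, as one sees by moving $u$ far to the right. For the remaining terms we move $u$ to the line $\Re(u)=\epsilon$, and use Minkowski's inequality together with \eqref{poly}. As there are only finitely many classes $\eta$, we obtain, after renaming $\epsilon$,
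$$
\|L^S(s,\pi\otimes\chi_d)\|\ll Y^{3/4+\epsilon}(1+|s|)^c
$$
on the line $\Re(s)=\half$. On the line $\Re(s)=3$, the same norm is $O(Y^{1/2})$. The Phragm\'en--Lindel\"of principle, applied to the vector-valued entire function $s\mapsto(L^S(s,\pi\otimes\chi_d))_d$, extends the bound to the whole strip. This proves Proposition \ref{ms}.

\end{document}
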